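\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{results}{Main results}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\overline{A}}
\newcommand{\bE}{\overline{E}}
\newcommand{\bH}{\overline{H}}
\newcommand{\bL}{\overline{L}}
\newcommand{\bM}{\overline{M}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
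\newcommand{\amu}{\widehat{\mu}}
\newcommand{\aDelta}{\widehat{\Delta}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Restriction theorems for stable hermitian sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the restriction theorem of Mehta and Ramanathan in Arakelov geometry. An arithmetically stable hermitian sheaf on a projective arithmetic variety stays stable on the divisor of almost every small section of a high power of the polarization. On an arithmetic surface, these restrictions are stable lattices over number fields. Semistability is not preserved, but we show that it is preserved asymptotically. As an application we obtain Bogomolov's inequality for arithmetically semistable bundles in every dimension.
\end{abstract}

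\section{Introduction}

Over a field, the stability of a sheaf can be read off from its restrictions to subvarieties. Mehta and Ramanathan \cite{MR82,MR84} showed that a slope-(semi)stable sheaf keeps this property on a general hypersurface of large degree. Flenner \cite{Flenner} and Langer \cite{Langer} obtained effective versions, and Pavel \cite{Pavel} extended the theorem to the stability notions defined by truncated Hilbert polynomials. These results carry the theory from curves and surfaces to higher dimensions.

Slope stability also exists over $\Z$. In dimension one it is the stability of hermitian lattices over number fields, due to Stuhler \cite{Stuhler} and Grayson \cite{Grayson}. Moriwaki defined it on arithmetic surfaces \cite{Mo94} and then in all dimensions \cite{Mo06}, where he constructed Harder--Narasimhan filtrations. The tensor product theorem conjectured by Bost was recently proved by Chen and Yuan \cite{ChenYuan}. To our knowledge, however, there has been no restriction theorem for arithmetic stability. The restriction theorem used in Arakelov geometry so far, as in \cite{Mo95}, concerns the geometric stability of the generic fibre. That notion ignores the metric and the model, and becomes empty on arithmetic curves.

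The known proofs do not adapt directly. A linear system over $\Z$ is a finite set, so it has no generic member to specialize and no tangent directions. The proofs through Bogomolov's inequality need a normal divisor, and on an arithmetic surface normality is a problem about square factors of discriminants.

\begin{results}
Let $X$ be an integral scheme of dimension $n+1\geq 2$, flat and projective over $\Z$, and let $\bH$ be an ample hermitian line bundle on $X$. A section $s\in H^0(X,mH)$ is \emph{small} if $\|s\|\leq 1$ on $X(\C)$. We say that a property holds for \emph{almost all} $D\in|m\bH|$ if the proportion of small sections $s$ such that $D=\dv(s)$ has this property tends to $1$ as $m\to\infty$. By a theorem of Charles \cite{Charles}, almost all $D$ are integral. We polarize them by $\bH|_D$.

The hermitian sheaves below include all hermitian vector bundles, as well as the hermitian torsion-free sheaves of \cite{Mo06}. Stability always means arithmetic slope stability (see Definition~\ref{def:stable}).

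\begin{theorem}\label{thm:stable}
If $\bE$ is a stable hermitian sheaf on $X$, then $\bE|_D$ is stable for almost all $D\in|m\bH|$.
\end{theorem}

We assume nothing about the singularities of $X$ or the geometric stability of $E_\Q$. For $n=1$ the divisor $D$ is the closure of an algebraic point $x$, and the conclusion is that the fibre $\bE_x$ is a stable lattice over the full ring of integers of $\Q(x)$.

The same statement for semistability is false: there is a semistable bundle on $\PP^1_\Z$ whose fibre at every algebraic point is unstable (Example~\ref{ex:semistable}). It is replaced by the next theorem, in which $d_k(\bE)$ denotes the largest arithmetic degree of a subsheaf of rank $k$.

\begin{theorem}\label{thm:HN}
Let $\bE$ be any hermitian sheaf on $X$ and let $\eps>0$. For almost all $D\in|m\bH|$ we have
\[
|d_k(\bE|_D)-m\,d_k(\bE)|\leq\eps m\qquad(1\leq k\leq\rk E),
\]
and the Harder--Narasimhan filtration of $\bE|_D$ refines the restriction of that of $\bE$.
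\end{theorem}

Both results follow from a specialization theorem for rational points in an arbitrary fibration. Let $\pi:Y\to X$ be a dominant projective morphism with $Y$ integral, and let $\bL$ be a hermitian line bundle on $Y$ that is ample on the generic fibre of $\pi$. For $Z=X$ or $Z=D$, let $Y(Z)$ be the set of rational points of the fibre over the generic point of $Z$. Let $h$ be the unnormalized height on $Y(Z)$ defined by $\bL$ and $\bH$ in \eqref{eq:height}.

\begin{theorem}\label{thm:special}
Let $B\in\R$ and $\eps>0$. The set $\Sigma=\{\Gamma\in Y(X):h(\Gamma)\leq B\}$ is finite, and for almost all $D\in|m\bH|$ the following hold.
\begin{enumerate}[(1),nosep]
\item Every $\Gamma\in\Sigma$ has a specialization $\Gamma_D\in Y(D)$, and $|h(\Gamma_D)-m\,h(\Gamma)|\leq\eps m$.
\item Every $P\in Y(D)$ with $h(P)\leq Bm$ equals $\Gamma_D$ for a unique $\Gamma\in\Sigma$.
\end{enumerate}
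\end{theorem}

Part (2) is the main point, and we prove it by counting. The small sections define at least $\exp(c_0m^{n+1})$ divisors, up to a bounded factor, for some $c_0>0$. We show that far fewer subvarieties of $Y$ are available as lifts of small height, once those lying on finitely many fixed multisections are set aside. Charles's Bertini theorem then rules out the multisections of degree at least two. For the count we encode a subvariety by a few small equations. Couveignes \cite{Couveignes} used this idea to enumerate number fields, and the total number of arithmetic cycles of bounded height was estimated by Moriwaki \cite{Mo04}. A geometric relative of Theorem~\ref{thm:special} is the study of sections over general curves in \cite{GHMS}.

Like the original theorems of Mehta and Ramanathan, our results give no effective bound on $m$. They concern slope stability only, and we do not treat an arithmetic version of the higher truncations in \cite{Pavel}. We also leave open the range of heights in Theorem~\ref{thm:special}.

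\begin{question}
Is there $c>0$ such that, for almost all $D\in|m\bH|$, every $P\in Y(D)$ with $h(P)\leq cm^2$ is the specialization of a point of $Y(X)$?
\end{question}

We give two applications in Section~\ref{sec:applications}. First, a single sequence of algebraic points computes the Harder--Narasimhan polygons of all hermitian sheaves on $X$ from their fibres (Theorem~\ref{thm:points}). Second, every arithmetically semistable bundle on a regular $X$ satisfies Bogomolov's inequality $\aDelta(\bE)\cdot\bH^{n-1}\geq 0$ (Theorem~\ref{thm:bogomolov}). Moriwaki proved this inequality for arithmetically semistable bundles on surfaces \cite{Mo94}, and for geometrically semistable bundles in all dimensions \cite{Mo95}.
\end{results}

\section{Preliminaries}

An \emph{arithmetic variety} is an integral scheme, flat and projective over $\Z$. All metrics are smooth and invariant under complex conjugation. Line bundles are written additively, and we omit pull-backs from the notation. We write $\bL(c)$ for $\bL$ with its norm multiplied by $e^{-c}$.

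Following \cite{Charles}, we call $\bH$ \emph{ample} if $H$ is ample, the metric is positive, and $H^0(X,mH)$ has a basis of sections of supremum norm $<1$ for $m\gg0$. By \cite[Sect.~2.1]{Charles}, ampleness passes to arithmetic subvarieties, and there is $\eps_0>0$ such that
\begin{equation}\label{eq:basis}
H^0(X,mH)\text{ has a basis of sections of norm}\leq e^{-\eps_0m}\text{ for }m\gg0.
\end{equation}
We fix $X$, $\bH$ and $\eps_0$. For an arithmetic subvariety $Z\subset X$ of dimension $j+1$ we put $\deg Z=H^j\cdot Z_\Q$, computed over $\Q$.

\subsection*{Heights}

We use the arithmetic intersection numbers $(\bL_0\cdots\bL_j\,|\,Z)$ of hermitian line bundles on a cycle $Z$ of dimension $j+1$; see \cite[Sect.~2.3]{BGS} and \cite[Sect.~1]{Zhang}. They are multilinear and satisfy the projection formula. If $Z$ is an arithmetic variety and $t$ is a non-zero section of $\bM$ on $Z$, then
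\begin{equation}\label{eq:induction}
(\bL_1\cdots\bL_j\,|\dv t)=(\bM\cdot\bL_1\cdots\bL_j\,|\,Z)+\int_{Z(\C)}\log\|t\|\;c_1(\bL_1)\cdots c_1(\bL_j).
\end{equation}
In particular, replacing $\bM$ by $\bM(c)$ adds $c\,(L_1\cdots L_j\cdot Z_\Q)$ to the intersection number.

A hermitian line bundle is \emph{nef} if its curvature is semipositive and its degree on every integral one-dimensional subscheme is non-negative. Nefness is preserved by pull-back, and intersection numbers of nef line bundles on effective cycles are non-negative \cite[Sect.~2]{Mo00}. By \eqref{eq:basis}, both $\bH$ and $\bH(-\eps_0)$ are nef.

Let $\pi:Y\to X$ and $\bL$ be as in the introduction, and let $Z\subset X$ be an arithmetic subvariety of dimension $j+1$. By taking closures, we identify $Y(Z)$ with the set of arithmetic subvarieties $P\subset Y$ that map birationally onto $Z$. Their height is
\begin{equation}\label{eq:height}
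h(P)=(\bL\cdot\bH^j\,|\,P).
\end{equation}
If $\Gamma\in Y(X)$ and $\Gamma\to X$ is an isomorphism near the generic point of $Z$, then the strict transform of $Z$ is the \emph{specialization} $\Gamma_Z\in Y(Z)$.

\subsection*{Arithmetic stability}

By a \emph{hermitian sheaf} $\bE$ on $X$ we mean a hermitian vector bundle on an arithmetic variety $X'$ equipped with a birational morphism $X'\to X$. If this morphism is an isomorphism near the generic point of $Z$, then $\bE|_Z$ is the restriction to the strict transform of $Z$.

Let $r=\rk E$ and $1\leq k\leq r$. Let $Y_k\to X'$ be the Grassmann bundle of rank $k$ subbundles of $E$. Let $\bL$ be the dual of the determinant of the universal subbundle, with the induced metric. A saturated subsheaf $F\subset E$ of rank $k$ is the same as a $k$-dimensional subspace of the fibre of $E$ at the generic point, hence the same as a point $\Gamma_F\in Y_k(X)$. We set
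\[
\adeg F=-h(\Gamma_F),\qquad \amu(F)=\adeg F/k.
\]
These numbers do not change under birational pull-back. For normal $X$, the number $\adeg F$ is Moriwaki's degree $\widehat c_1(\overline F)\cdot\bH^n$ for the induced metric on $F$ \cite[Sect.~2]{Mo06}. In dimension one it is the usual degree of a sublattice over the normalization.

\begin{definition}\label{def:stable}
A hermitian sheaf $\bE$ is \emph{stable} (resp.\ \emph{semistable}) if $\amu(F)<\amu(E)$ (resp.\ $\leq$) for every saturated $F\subset E$ with $0<\rk F<\rk E$.
\end{definition}

Only finitely many $F$ have degree above a given bound; see \cite[Thm.~3.1]{Mo06}, or the finiteness statement of Theorem~\ref{thm:special}. So $d_k(\bE)=\max\{\adeg F:\rk F=k\}$ exists, and
\begin{equation}\label{eq:criterion}
\bE\text{ is stable}\iff d_k(\bE)/k<d_r(\bE)/r\ \text{ for }0<k<r.
\end{equation}
Put $d_0=0$ and $\amu_{\max}(\bE)=\max_{k\geq1}d_k(\bE)/k$. The \emph{Harder--Narasimhan polygon} is the upper concave hull of the points $(k,d_k)$. Each of its vertices is attained by exactly one saturated subsheaf, and these subsheaves form the Harder--Narasimhan filtration; see \cite{Grayson}, \cite{Mo06} and \cite[Ch.~4]{ChenMoriwaki}.

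\subsection*{Small sections}

We shall use the following form of the arithmetic Bertini theorem.

\begin{theorem}[Charles {\cite[Sect.~1.2]{Charles}}]\label{thm:bertini}
Almost all $D=\dv(s)\in|m\bH|$ are prime divisors. If $f:W\to X$ is a dominant morphism of arithmetic varieties, then for almost all $s$ the divisor $\dv(f^*s)$ is prime, once the components mapping to closed points are discarded.
\end{theorem}

A prime divisor $D\in|m\bH|$ is an arithmetic variety of dimension $n$, and by \eqref{eq:induction}
\begin{equation}\label{eq:D}
\deg D=m\deg X,\qquad (\bH^n\,|\,D)\leq m\,(\bH^{n+1}\,|\,X).
\end{equation}

Write $\Lambda_m=H^0(X,mH)$, and let $S_m\subset\Lambda_m$ be the set of small sections. The rank $r_m$ of $\Lambda_m$ is asymptotic to $m^n\deg X/n!$. The next two lemmas are close to results of Charles \cite[Sect.~2]{Charles} and Wilms \cite{Wilms}. We prove the forms that we need.

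\begin{lemma}\label{lem:packing}
Fix $c>0$ and let $m$ be large in terms of $c$. Let $T\subset\Lambda_m$ be a non-empty set of sections of norm $\leq e^{-cm}$. If $S\subset S_m$ and the translates $S+w$, for $w\in T$, are pairwise disjoint, then $\#S/\#S_m\leq 2/\#T$.
\end{lemma}

\begin{proof}
By \eqref{eq:basis}, $\Lambda_m$ has a fundamental domain inside the ball of radius $\theta_m=r_me^{-\eps_0m}$ of $\Lambda_m\otimes\R$. Comparing volumes, the number of sections of norm $\leq 1+e^{-cm}$ is at most
\[
\left(\frac{1+e^{-cm}+\theta_m}{1-\theta_m}\right)^{r_m}\#S_m\leq 2\,\#S_m.
\]
All the translates consist of such sections.
\end{proof}

\begin{lemma}\label{lem:small}
\begin{enumerate}[(1)]
\item Let $z\in X$ be a closed point and let $I\subset\cO_{X,z}$ be an ideal of finite index $q$. For $m\gg0$, the proportion of $s\in S_m$ that vanish modulo $I$ is at most $2/q$.
\item There is $c_0>0$ such that, for $m\gg0$ and every prime divisor $D$, the proportion of $s\in S_m$ with $\dv(s)=D$ is at most $\exp(-c_0m^{n+1})$.
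\item Let $\Gamma\to X$ be a birational morphism of arithmetic varieties, let $\alpha$ be a smooth $(n,n)$-form on a resolution of $\Gamma_\C$, and let $\eps>0$. Then $\left|\int\log\|s\|\,\alpha\right|\leq\eps m$ for almost all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $m\gg0$, reduction modulo $I$ maps $\Lambda_m$ onto a group of order $q$. Every element of this group is the image of a sum of at most $q$ vectors of the basis \eqref{eq:basis}. Apply Lemma~\ref{lem:packing} to a set $T$ of such representatives.

(2) If $\dv(s)=\dv(s')=D$, then $X$ is regular at the generic point of $D$, and $s'/s$ is a unit on the normalization of $X$. Hence $s'/s$ lies in the algebraic closure of $\Q$ in the function field of $X$. Let $\kappa$ be the degree of this number field. The sections with divisor $D$ then span a subspace $V\subset\Lambda_m\otimes\Q$ of dimension at most $\kappa$.

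Choose $r_m-\kappa$ vectors of the basis \eqref{eq:basis} that are independent modulo $V$. Let $T$ consist of their combinations with integer coefficients in $[0,e^{\eps_0m/2}]$. These have norm at most $e^{-\eps_0m/3}$, and $\log\#T\geq(r_m-\kappa)\eps_0m/2$. Now apply Lemma~\ref{lem:packing}.

(3) Let $0<\delta<\min(1,\eps_0)$, and let $z\in X(\C)$ lie on a single irreducible component $X_1$ of $X_\C$. We first show that
\begin{equation}\label{eq:point}
\|s(z)\|\geq e^{-\delta m}\quad\text{for almost all }s.
\end{equation}
Since $H$ is ample and its metric is semipositive, there are $a>0$ and a non-zero $l\in H^0(X_1,aH)$ with $\sup\|l\|\leq e^{\delta a/5}\|l(z)\|$; see \cite[Thm.~0.2]{Mo15}. High powers of $l$ extend to $X_\C$. Multiply them by finitely many fixed sections, one in each residue class of degrees modulo $a$, that vanish on the other components but not at $z$. After rescaling, we get for every $m\gg0$ a complex section of $mH$ of norm $\leq1$ whose norm at $z$ is at least $2e^{-\delta m/4}$.

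Its real or imaginary part is an element $u\in\Lambda_m\otimes\R$ with $\sup\|u\|\leq1$ and $\|u(z)\|\geq e^{-\delta m/4}$. Choose $w\in\Lambda_m$ within distance $\theta_m$ of $e^{-\delta m/2}u$. For $m\gg0$,
\[
\sup\|w\|\leq2e^{-\delta m/2},\qquad\|w(z)\|\geq2e^{-\delta m}.
\]
The translates of $\{s\in S_m:\|s(z)\|<e^{-\delta m}\}$ by $w,2w,\dots,mw$ are therefore disjoint. Lemma~\ref{lem:packing} gives \eqref{eq:point}.

Let $M$ be a connected component of the resolution. We may assume that $\alpha$ is a volume form on $M$ of total mass $1$. The function $\varphi_s=m^{-1}\log\|s\|\leq0$ is $c_1(\bH)$-plurisubharmonic on $M$. By \eqref{eq:point}, $\sup_M\varphi_s\geq-1$ for almost all $s$. The functions with these properties have $L^2$-norm bounded by a constant $C$ that does not depend on $\delta$ \cite[Ch.~8]{GZ}.

By \eqref{eq:point} and dominated convergence, the average over $s\in S_m$ of the volume of $\{\varphi_s<-\delta\}$ tends to zero. So this volume is at most $\delta^2$ for almost all $s$. The Cauchy--Schwarz inequality now gives $\int_M|\varphi_s|\,\alpha\leq(1+C)\delta$, and $\delta$ can be taken arbitrarily small.
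\end{proof}

Let $R\subset X$ be a fixed integral closed subscheme of positive dimension. Apply part (1) at a closed point $z\in R$ to the ideals $I_R+\mathfrak m_z^j$, whose index tends to infinity. We find that almost no $s$ vanishes on $R$. In particular, \emph{almost all $D$ meet any given dense open subset of $X$}, since otherwise $D$ is a component of its complement.

\section{Restriction theorems for arithmetic stability}

We prove Theorem~\ref{thm:special} first, and deduce the two restriction theorems at the end of the section. Fix a closed embedding $Y\subset\PP^N_\Z$. Let $\bA$ be $\cO(1)$ with the Fubini--Study metric, which is nef. It defines the absolute logarithmic Weil height on $\PP^N(\overline\Q)$, with the euclidean norm at the infinite places.

Subvarieties of $\PP^N_\Q$ are understood to be integral, but need not be geometrically integral. We call such a subvariety \emph{$\beta$-small} if its algebraic points of Weil height $\leq\beta$ are Zariski dense in it.

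\subsection*{Lifts of small height}

Our first task is to bound the projective invariants of $P\in Y(D)$ in terms of $h(P)$.

\begin{lemma}\label{lem:invariants}
Let $P\subset Y$ be an arithmetic subvariety of dimension $j+1$, and let $\beta>0$. Suppose that $H^j\cdot P_\Q>0$ and
\[
(\bA\cdot\bH^j\,|\,P)\leq\beta\,(H^j\cdot P_\Q).
\]
Then $P_\Q$ is $\beta$-small, and its degree in $\PP^N$ is at most $(\beta/\eps_0)^j\,(H^j\cdot P_\Q)$.
\end{lemma}

\begin{proof}
Both claims are clear for $j=0$, so let $j\geq1$. From $(\bA\cdot\bH(-\eps_0)\cdot\bH^{j-1}\,|\,P)\geq0$ we get
\[
A\cdot H^{j-1}\cdot P_\Q\leq(\beta/\eps_0)\,(H^j\cdot P_\Q).
\]
The bound on the degree follows from the Khovanskii--Teissier inequality \cite[Thm.~1.6.1]{Lazarsfeld}
\[
(A^j\cdot P_\Q)\,(H^j\cdot P_\Q)^{j-1}\leq(A\cdot H^{j-1}\cdot P_\Q)^j.
\]

We prove density by induction on $j$. Let $R$ be the closure in $P$ of a proper closed subset of $P_\Q$. By the remark after Lemma~\ref{lem:small}, there is a small section $t$ of some $aH$ whose pull-back vanishes neither on $P$ nor on any component of $R$. Write $\dv(t|_P)=\sum_ie_iP_i$. By \eqref{eq:induction},
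\[
\sum_ie_i(\bA\cdot\bH^{j-1}\,|\,P_i)\leq a\,(\bA\cdot\bH^j\,|\,P)\leq\beta\sum_ie_i(H^{j-1}\cdot P_{i,\Q}).
\]
All terms are non-negative and the last sum is positive. So some $P_i$ is an arithmetic variety that satisfies the hypotheses with $j-1$ in place of $j$. It is not contained in $R$, since otherwise it would be a component of $R$. By induction, $P_{i,\Q}$ contains a point of height $\leq\beta$ outside $R$.
\end{proof}

\begin{cor}\label{cor:bounded}
Given $B\in\R$, there are $\beta\geq1$, an integer $C\geq1$ and a dense open subset $U\subset X$ with the following properties.
\begin{enumerate}[(1),nosep]
\item If $\Gamma\in Y(X)$ and $h(\Gamma)\leq B$, then $\Gamma_\Q$ is $\beta$-small of degree $\leq C$.
\item If $D\in|m\bH|$ is prime and meets $U$, and $P\in Y(D)$ has $h(P)\leq Bm$, then $P_\Q$ is $\beta$-small of degree $\leq Cm$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $b>0$ such that $bL-A$ is globally generated on the generic fibre of $\pi$. Then choose $b'>0$ such that $\pi_*\cO(bL-A)\otimes\cO(b'H)$ is globally generated. Put $\bM=b\bL-\bA+b'\bH$. Finitely many sections of $M$ have no common zero over some dense open subset $U\subset X$. Let $e^{c}$ be a bound for their norms.

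Let $Z$ be an arithmetic subvariety of dimension $j+1$ that meets $U$, and let $P\in Y(Z)$. One of these sections does not vanish on $P$, so \eqref{eq:induction} gives $(\bM\cdot\bH^j\,|\,P)\geq-c\deg Z$. In other words,
\[
(\bA\cdot\bH^j\,|\,P)\leq b\,h(P)+b'(\bH^{j+1}\,|\,Z)+c\deg Z.
\]
By \eqref{eq:D}, in both cases the right side is at most $\beta\deg Z$, for a constant $\beta\geq1$ independent of $m$. Since $H^j\cdot P_\Q=\deg Z$, Lemma~\ref{lem:invariants} applies.
\end{proof}

\subsection*{Counting subvarieties}

For a form $f$ with integer coefficients, let $|f|$ be the largest absolute value of a coefficient.

\begin{lemma}\label{lem:siegel}
Let $P\subset\PP^N_\Q$ be $\beta$-small. Consider $M$ distinct monomials of degree $a$, whose restrictions to $P$ span a space of dimension $\rho$. Then the space $K$ of their linear combinations that vanish on $P$ has a basis $f_1,\dots,f_{M-\rho}$ of integral forms with
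\[
\sum_i\log|f_i|\leq\rho a\beta.
\]
\end{lemma}

\begin{proof}
The set of points of height $\leq\beta$ is Galois invariant, so it is dense in $P_{\overline\Q}$. We can therefore choose $\rho$ such points for which the $\rho\times M$ matrix of values of the monomials has rank $\rho$. Its kernel is $K\otimes\overline\Q$, and each row has height at most $a\beta$. A subspace has the same height as its annihilator. By Hadamard's inequality, the logarithmic height of $K$ is thus at most $\rho a\beta$. By Siegel's lemma in the form of Bombieri and Vaaler \cite[Thm.~2]{BV}, $K$ has an integral basis for which $\sum_i\log|f_i|$ is at most this height.
\end{proof}

A subvariety of degree $\leq\delta$ is cut out set-theoretically by the forms of degree $\delta$ that vanish on it. Applying the lemma to all monomials of degree $\delta$, we obtain the following well-known finiteness statement.

\begin{cor}\label{cor:finite}
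There are only finitely many $\beta$-small subvarieties of $\PP^N_\Q$ of degree $\leq\delta$.
\end{cor}

We come to the key estimate. Let $\mathcal P(d)$ be the set of $\beta$-small subvarieties of $\PP^N_\Q$ of dimension $n-1$ and degree $\leq d$. What matters below is that the constant $c$ can be arbitrarily small.

\begin{prop}\label{prop:count}
For every $c>0$ there is a closed subset $W\subset\PP^N_\Q$ of dimension $\leq n$ such that, for all $d\gg0$,
\[
\#\{P\in\mathcal P(d):P\not\subset W\}\leq\exp(c\,d^{n+1}).
\]
\end{prop}

\begin{proof}
Choose $\eta>0$ with $2N\beta\eta^n<c$, and then an integer $\delta>\max(1,2n/\eta)$. Call a subvariety $V\subset\PP^N_\Q$ \emph{large} if either $\dim V>n$, or $\dim V=n$ and $\deg V\geq\delta$.

\emph{Step 1: the set $W$.} Let $V$ have dimension $n$ and degree $<\delta$. Suppose that it contains a $\beta$-small subvariety $P$ of dimension $n-1$ and degree $>\delta^2$. By B\'ezout's theorem, a form of degree $\delta$ vanishes on $P$ if and only if it vanishes on $V$. By Lemma~\ref{lem:siegel}, the space of these forms has an integral basis bounded in terms of $N$, $\delta$ and $\beta$ only. This space determines $V$, so there are finitely many such $V$.

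Let $W$ be the union of these subvarieties and of the finitely many members of $\mathcal P(\delta^2)$. If $P\in\mathcal P(d)$ is not contained in $W$, then every subvariety that strictly contains $P$ is large.

\emph{Step 2: Hilbert functions.} Set
\[
a=\lceil\eta d\rceil,\qquad\rho=d\binom{a+n-1}{n-1}.
\]
By Chardin's bound \cite{Chardin}, the Hilbert function in degree $a$ of a subvariety of dimension $n-1$ and degree $\leq d$ is at most $\rho$.

If $V$ is large, a general linear projection to $\PP^{n+1}$ is either dominant on $V$, or maps $V$ onto a hypersurface of degree $\geq\delta$. For $a\geq\delta$, the Hilbert function of $V$ in degree $a$ is therefore at least
\[
\sum_{i=0}^{\delta-1}\binom{a-i+n}{n}.
\]
As $d\to\infty$, the ratio of this sum to $\rho$ tends to $\delta\eta/n>2$. So for $d\gg0$, with a threshold independent of $V$, every large $V$ admits a set $\mathcal M_V$ of $2\rho$ monomials of degree $a$ that are linearly independent on $V$. We fix one such set for each large $V$.

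\emph{Step 3: encoding.} Let $P\in\mathcal P(d)$ with $P\not\subset W$. We construct a chain of subvarieties
\[
\PP^N=V_0\supset V_1\supset\dots\supset V_{N-n+1}=P.
\]
If $V_i\neq P$, then $V_i$ is large. The restrictions to $P$ of the $2\rho$ monomials in $\mathcal M_{V_i}$ span a space of dimension at most $\rho$. Lemma~\ref{lem:siegel} thus gives a non-zero integral combination $f_i$ of these monomials that vanishes on $P$ and satisfies $|f_i|\leq e^{a\beta}$. By the choice of $\mathcal M_{V_i}$, it does not vanish on $V_i$. Let $V_{i+1}$ be a component of $V_i\cap\{f_i=0\}$ that contains $P$.

Once $V_i$ is known, there are at most $(3e^{a\beta})^{2\rho}$ possibilities for $f_i$. Given $f_i$, B\'ezout's theorem leaves at most $a^N$ possibilities for $V_{i+1}$. The chain has at most $N$ steps, so the logarithm of the number of possible $P$ is at most
\[
N\bigl(2\rho(a\beta+\log3)+N\log a\bigr)=\Bigl(\frac{2N\beta\eta^n}{(n-1)!}+o(1)\Bigr)d^{n+1}.
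\]
By the choice of $\eta$, this is at most $c\,d^{n+1}$ for $d\gg0$.
\end{proof}

\subsection*{The specialization theorem}

It remains to control the height of a fixed point under specialization.

\begin{lemma}\label{lem:height}
Let $\Gamma\in Y(X)$ and $\eps>0$. For almost all $D\in|m\bH|$, the specialization $\Gamma_D$ is defined and $|h(\Gamma_D)-m\,h(\Gamma)|\leq\eps m$.
\end{lemma}

\begin{proof}
Let $\widetilde\Gamma$ be the normalization of $\Gamma$. The morphism $g:\widetilde\Gamma\to X$ is an isomorphism over a dense open subset $U$. Let $G_1,\dots,G_l$ be the prime divisors of $\widetilde\Gamma$ that lie over $X\setminus U$. For almost all $s$, the divisor $D=\dv(s)$ is prime and meets $U$. Then $\dv(g^*s)$ is the sum of the strict transform of $D$ and $\sum_i\ord_{G_i}(s)\,G_i$. By \eqref{eq:induction},
\[
h(\Gamma_D)-m\,h(\Gamma)=\int_{\widetilde\Gamma(\C)}\log\|s\|\,c_1(\bL)\,c_1(\bH)^{n-1}-\sum_i\ord_{G_i}(s)\,(\bL\cdot\bH^{n-1}\,|\,G_i).
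\]
Lemma~\ref{lem:small}(3) bounds the integral.

To bound the sum, fix $G=G_i$ and a closed point $z\in g(G)$. The valuation $\ord_G$ is non-negative on $\cO_{X,z}$. Put
\[
\mathfrak a_j=\{f\in\cO_{X,z}:\ord_Gf\geq j\},\qquad I_j=\mathfrak a_j+\mathfrak m_z^j.
\]
The decreasing sequence $(I_j)$ does not stabilize. Indeed, by Krull's intersection theorem a stable value would lie in every $\mathfrak a_j$, and hence be zero, which is absurd. So the index of $I_j$ tends to infinity. By Lemma~\ref{lem:small}(1), for every $\theta>0$ there is $j$ such that the proportion of $s\in S_m$ with $\ord_G(s)\geq j$ is at most $\theta$ for $m\gg0$. It follows that $\ord_G(s)\leq\sqrt m$ for almost all $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
The set $\Sigma$ is finite by Corollaries~\ref{cor:bounded} and \ref{cor:finite}, so part (1) follows from Lemma~\ref{lem:height}. Distinct members of $\Sigma$ are disjoint over a dense open subset of $X$. This gives the uniqueness in part (2).

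For existence, take $\beta$, $C$ and $U$ from Corollary~\ref{cor:bounded}, and $c_0$ from Lemma~\ref{lem:small}(2). Let $W$ be given by Proposition~\ref{prop:count} for $c=c_0/(2C^{n+1})$. We may restrict attention to prime divisors $D$ that meet $U$.

If $P\in Y(D)$ and $h(P)\leq Bm$, then $P_\Q\in\mathcal P(Cm)$. Moreover $P_\Q$ determines $D=\pi(P)$. So at most $\exp(c_0m^{n+1}/2)$ divisors $D$ admit such a $P$ with $P_\Q\not\subset W$. By Lemma~\ref{lem:small}(2), these divisors account for a proportion at most $\exp(-c_0m^{n+1}/2)$ of the small sections.

Let $W_1,\dots,W_l$ be the closures in $Y$ of the irreducible components of $W\cap Y_\Q$. They are arithmetic varieties of dimension $\leq n+1$, and they do not depend on $m$. We have shown that, for almost all $D$, every $P\in Y(D)$ with $h(P)\leq Bm$ lies on some $W_i$.

If $W_i$ does not dominate $X$, then almost no $D$ lies in its image. Otherwise $W_i\to X$ is generically finite, say of degree $e$. For almost all $D$ this map is finite \'etale near the generic point of $D$. By Theorem~\ref{thm:bertini}, the fibre over this point is then a single point of degree $e$. Hence $P\subset W_i$ forces $e=1$, which means that $W_i\in Y(X)$ and $P=(W_i)_D$. Finally, if $h(W_i)>B$, then $h((W_i)_D)>Bm$ for almost all $D$ by Lemma~\ref{lem:height}. So $W_i\in\Sigma$.
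\end{proof}

\subsection*{The case of hermitian sheaves}

\begin{proof}[Proof of Theorem~\ref{thm:HN}]
Fix $k$ and apply Theorem~\ref{thm:special} to $Y_k\to X$. For almost all $D$, the set $Y_k(D)$ parametrizes the saturated subsheaves of rank $k$ of $E|_D$, and $-h$ is their degree.

Write $d_k=d_k(\bE)$. By finiteness, we may shrink $\eps$ so that every saturated $F\subset E$ of rank $k$ with $\adeg F\geq d_k-\eps$ has degree exactly $d_k$. Take $B=-d_k+\eps$. By part (1) of Theorem~\ref{thm:special}, these subsheaves specialize to subsheaves of $E|_D$ whose degree is within $\eps m$ of $md_k$. In particular $d_k(\bE|_D)\geq-Bm$. By part (2), every subsheaf that attains $d_k(\bE|_D)$ is one of these specializations. This proves the estimate.

Suppose that $(k,d_k)$ is a vertex of the polygon of $\bE$. This is an open condition on $(d_1,\dots,d_r)$, so the polygon of $\bE|_D$ has a vertex at $k$ for almost all $D$. We have just seen that the subsheaf attaining this vertex is the specialization of a subsheaf of rank $k$ and degree $d_k$. The latter is the term of rank $k$ in the Harder--Narasimhan filtration of $\bE$.
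\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The strict inequalities in \eqref{eq:criterion} define an open cone in $\R^r$. It contains $(d_k(\bE))_k$, so by Theorem~\ref{thm:HN} it contains $(d_k(\bE|_D)/m)_k$ for almost all $D$.
\end{proof}

The next example shows that Theorem~\ref{thm:stable} has no exact counterpart for semistability.

\begin{example}\label{ex:semistable}
Let $X=\PP^1_\Z$, and let $\bH$ be $\cO(1)$ with the Fubini--Study norm multiplied by $e^{-1}$. Let $\bM$ be the trivial line bundle with $\|1\|=e^{-\varphi}$, where
\[
\varphi(z)=\frac{1}{2+|z|^2}-(1-\log2).
\]
Since $\int_0^\infty\frac{dt}{(2+t)(1+t)^2}=1-\log2$, we have $\adeg\bM=\int\varphi\,c_1(\bH)=0$. The orthogonal sum $\bE=\bM\oplus\overline{\cO}$ is semistable, because every subsheaf of rank one maps non-trivially, with norm $\leq1$, to one of the summands.

At a closed point $x\in\PP^1_\Q$ of degree $d$, the degree of $\bM_x$ is the sum of the values of $\varphi$ at the conjugates of $x$. This sum is an algebraic number plus $d\log2$, so it is non-zero. Hence no fibre $\bE_x$ is semistable.
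\end{example}

\section{Applications: stable fibres and Bogomolov's inequality}\label{sec:applications}

Almost every $D$ is again an arithmetic variety with an ample polarization, so we can apply Theorem~\ref{thm:HN} repeatedly. Since $\deg D=m\deg X$, this gives the following.

\begin{lemma}\label{lem:iterate}
Let $0\leq j\leq n$ and $\eps>0$. Let $U\subset X$ be a dense open subset, and let $\bE_1,\dots,\bE_l$ be hermitian sheaves on $X$. There is an arithmetic subvariety $Z$ of dimension $j+1$ that meets $U$, such that all $\bE_i|_Z$ are defined and
\[
\left|\frac{d_k(\bE_i|_Z)}{\deg Z}-\frac{d_k(\bE_i)}{\deg X}\right|\leq\eps\qquad\text{for all $i$ and $k$.}
\]
\end{lemma}

\subsection*{Fibres at algebraic points}

For a closed point $x\in X_\Q$, let $\bE_x$ be the hermitian lattice over the ring of integers of $\Q(x)$ obtained by restricting $\bE$ to the closure of $x$ and normalizing.

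\begin{theorem}\label{thm:points}
There is a sequence of closed points $x_i\in X_\Q$, with only finitely many terms in any proper closed subset, such that for every hermitian sheaf $\bE$ on $X$ and every $k$,
\[
\lim_{i\to\infty}\frac{d_k(\bE_{x_i})}{[\Q(x_i):\Q]}=\frac{d_k(\bE)}{\deg X}.
\]
In particular, if $\bE$ is stable, then $\bE_{x_i}$ is stable for all large $i$. Moreover, $\bE$ is semistable if and only if $\amu_{\max}(\bE_{x_i})-\amu(\bE_{x_i})=o([\Q(x_i):\Q])$.
\end{theorem}

\begin{proof}
Up to isomorphism there are countably many pairs consisting of a birational morphism $X'\to X$ and a vector bundle $E$ on $X'$. The metrics on each such $E$ form a separable space for the distance $\sup|\log(\|\cdot\|/\|\cdot\|')|$. Choose a countable dense set of metrics for each pair, and list the resulting hermitian sheaves as $\bE_1,\bE_2,\dots$. List also the countably many proper closed subsets of $X$.

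Apply Lemma~\ref{lem:iterate} with $j=0$ and $\eps=1/i$ to the sheaves $\bE_1,\dots,\bE_i$ and the complement of the first $i$ closed subsets. This gives a point $x_i$, and the limit formula holds for every sheaf on the list. Moving a metric by a distance $\eps$ changes $d_k(\bE|_Z)/\deg Z$ by at most $k\eps$, for every $Z$. So the formula holds for all metrics. The last assertions follow from \eqref{eq:criterion} and its analogue for semistability.
\end{proof}

\begin{cor}
Suppose that $X_\Q$ is normal. Let $E$ be a vector bundle on $X$ such that $E_\Q$ is slope-stable with respect to $H_\Q$ in the usual sense. Then, for every metric on $E$, the lattice $\bE_x$ is stable for a Zariski dense set of closed points $x\in X_\Q$.
\end{cor}

\begin{proof}
For $c\geq0$ the line bundle $\bH(c)$ is ample. Passing from $\bH$ to $\bH(c)$ adds $nc\,\mu_H(F_\Q)$ to $\amu(F)$, where $\mu_H$ is the usual slope. If $0<\rk F<r=\rk E$, then $\mu_H(F_\Q)\leq\mu_H(E_\Q)-1/r^2$. Since $\amu(F)\leq\amu_{\max}(\bE)$, the bundle $\bE$ is stable with respect to $\bH(c)$ for $c\gg0$. Now apply Theorem~\ref{thm:points} to this polarization.
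\end{proof}

\subsection*{Bogomolov's inequality}

For a hermitian vector bundle $\bE$ of rank $r$ on a regular arithmetic variety, put
\[
\aDelta(\bE)=2r\,\widehat c_2(\bE)-(r-1)\,\widehat c_1(\bE)^2.
\]

\begin{theorem}\label{thm:bogomolov}
Suppose that $X$ is regular, and let $\bE$ be a hermitian vector bundle of rank $r\geq2$ on $X$. Then
\begin{equation}\label{eq:bogomolov}
(\bH^{n+1}\,|\,X)\,(\aDelta(\bE)\cdot\bH^{n-1}\,|\,X)+r^2(r-1)\bigl(\amu_{\max}(\bE)-\amu(\bE)\bigr)^2\geq0.
\end{equation}
In particular, $(\aDelta(\bE)\cdot\bH^{n-1}\,|\,X)\geq0$ if $\bE$ is semistable.
\end{theorem}

\begin{proof}
We first reduce to a surface. For an arithmetic subvariety $Z\subset X$ of dimension $j+1\geq2$, consider the three numbers
\[
\frac{(\bH^{j+1}\,|\,Z)}{\deg Z},\qquad
\frac{(\aDelta(\bE)\cdot\bH^{j-1}\,|\,Z)}{\deg Z},\qquad
\frac{\amu_{\max}(\bE|_Z)-\amu(\bE|_Z)}{\deg Z}.
\]
The first is at least $\eps_0$, since $\bH(-\eps_0)$ is nef. The second is defined in \cite[Sect.~2.3]{BGS}. By \cite[Prop.~2.3.1]{BGS}, its numerator satisfies the projection formula and the analogue of \eqref{eq:induction}, with the Chern form of $\aDelta(\bE)$ in the integral.

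Suppose that $j\geq2$, and pass from $Z$ to a divisor $D\in|m\bH|_Z|$. For any $\eps>0$ and almost all $D$, each of the three numbers changes by at most $\eps$. For the first two this follows from Lemma~\ref{lem:small}(3), and for the third from Theorem~\ref{thm:HN}. So there are arithmetic surfaces $S\subset X$ on which the three numbers are arbitrarily close to their values on $X$. Since \eqref{eq:bogomolov} is homogeneous of degree two in these numbers, it suffices to prove it on such an $S$.

We may replace $S$ by a regular projective model \cite{Lipman}, which does not change the three numbers. Then $S$ has geometrically connected generic fibre over the ring of integers $H^0(S,\cO_S)$. Let $\mathcal C$ be the cone of classes in $\widehat{\mathrm{CH}}{}^1(S)_\R$ with positive square and positive degree on the generic fibre. It contains $\bH$.

If $\aDelta(\bE|_S)\geq0$ there is nothing to prove. Otherwise we use Moriwaki's instability theorem \cite{Mo94} in the quantitative form due to Naumann \cite[Thm.~1]{Naumann}. It provides a non-zero saturated subsheaf $F\subset E|_S$ such that
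\[
\xi=\frac{\widehat c_1(\overline F)}{\rk F}-\frac{\widehat c_1(\bE|_S)}{r}\in\mathcal C
\qquad\text{and}\qquad
\xi^2\geq-\frac{\aDelta(\bE|_S)}{r^2(r-1)}.
\]
For two classes in $\mathcal C$, the arithmetic Hodge index theorem gives $\xi\cdot\bH\geq(\xi^2\,\bH^2)^{1/2}$; see \cite[Sect.~2]{Naumann}. Therefore
\[
\amu_{\max}(\bE|_S)-\amu(\bE|_S)\geq\xi\cdot\bH\geq\left(-\frac{\aDelta(\bE|_S)\,\bH^2}{r^2(r-1)}\right)^{1/2}.
\]
This is \eqref{eq:bogomolov} on $S$.
\end{proof}

\end{document}
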